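\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{The three-dimensional Ising model slows down\\ more than mean-field theory predicts}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the correlation length of the nearest-neighbor Ising model on
$\Z^3$ is at least $(\beta_c-\beta)^{-3/5+o(1)}$ as $\beta\uparrow\beta_c$.
Hence its critical exponent $\nu$ cannot take the mean-field value $1/2$, and
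the relaxation time of the heat-bath dynamics is at least
$(\beta_c-\beta)^{-6/5+o(1)}$. The proof rests on a third-moment identity for
an exploration of the joint (Ising/random-cluster) model, valid on every graph.

The same identity shows that the susceptibility on $\Z^4$ diverges faster than
$(\beta_c-\beta)^{-1}$. It also bounds the integrated autocovariance of
two-point functions under the Swendsen-Wang dynamics by one plus the fourth
root of the variance of the number of open edges.
\end{abstract}

\section{Introduction}

The starting point of this work is Ullrich's article \cite{U}. There the
Swendsen-Wang and single-bond dynamics are written as operators on the joint
model of Edwards and Sokal \cite{ES}, and this is used to prove exponential
slowdown of the single-bond dynamics at a discontinuous Potts transition.
At a continuous transition one expects a slowdown by a power law instead. This
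\emph{critical slowing down} is the reason why cluster algorithms were
invented, and the basic example is the Ising model on $\Z^3$.

Write $t=\beta_c-\beta>0$. Mean-field theory predicts a correlation length
$\xi$ of order $t^{-1/2}$, and a susceptibility $\chi$ and a heat-bath
relaxation time of order $t^{-1}$ (see \cite{DLP} for the complete graph).
In three dimensions all three exponents are believed to be larger, with
$\xi\approx t^{-\nu}$ and $\nu\approx0.630$ \cite{KPSV}. Duminil-Copin and
Panis \cite{DCP} proved that the critical bubble diagram diverges for $d=3,4$,
so the usual sufficient condition for mean-field behavior fails. However, as
far as we know, the best exponent in a lower bound on $\xi$ for $d=3$ has
remained the mean-field one.

In this article we prove that on $\Z^3$
\[
\xi(\beta)\;\ge\; t^{-3/5}\,\exp\Bigl\{-C\sqrt{\log(1/t)}\Bigr\}
\]
for all small $t$ (Theorem~\ref{th:three}). It follows that the heat-bath
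dynamics on large tori has relaxation time at least $t^{-6/5+o(1)}$, measured in
sweeps (Corollary~\ref{coro:HB}). Neither statement assumes that critical
exponents exist. On $\Z^4$ we obtain $t\,\chi(\beta)\to\infty$
(Theorem~\ref{th:four}). Such corrections were known for the weakly coupled
$\varphi^4$ model \cite{HT,BBS}, but to our knowledge not for the
nearest-neighbor Ising model.

These results come from one inequality for arbitrary graphs
(Theorem~\ref{th:main}). We explore a single cluster of the joint model and,
after each step, correct a given observable so that its conditional mean stays
zero. Each correction increases the third moment of the observable by an
explicit amount, and at the end the third moment vanishes by spin-flip symmetry.
This limits the total influence that the edges can have on the observable.

The corrected observable also controls the Swendsen-Wang dynamics. Peres
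conjectured that its mixing time for the Ising model is $\mathcal{O}(n^{1/4})$
on every graph with $n$ vertices. This is the correct order for the critical
complete graph \cite{LNNP}. Polynomial bounds for all graphs go back to Guo and
Jerrum \cite{GJ}; see \cite{FGZ,CJMYZ} for recent progress. We obtain the
exponent $1/4$ for the integrated autocovariance of two-point functions on
bounded-degree graphs with bounded specific heat (Corollary~\ref{coro:SW}).
This does not bound the spectral gap or the mixing time, and we do not settle
the conjecture.

The closest earlier inequalities are of two kinds. Theorem~\ref{th:main} is a
quantitative form of the GHS inequality \cite{GHS}. A different one, involving
the bubble diagram, is due to Aizenman and Fern\'andez \cite{AF}. For product
measures, the idea of bounding influences by the probability that an exploration
examines a coordinate is due to O'Donnell and Servedio \cite{OS}, and it was
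applied to percolation by Dewan and Muirhead \cite{DM}. Their bounds use second
moments and independence. The new ingredient here is the third-moment identity,
which takes the place of independence. The step from correlation length to
spectral gap is an argument of Gosset and Huang \cite{GH}.

\section{The models} \label{sec:models}

Let $G=(V,E)$ be a finite graph, $\beta>0$ and $p=1-e^{-\beta}$. For
$\sigma\in\{-1,1\}^V$ and $e=\{v,w\}$ put
$\ind_e=\ind(\sigma_v=\sigma_w)=(1+\sigma_v\sigma_w)/2$. The \emph{Ising model}
is the probability measure
\[
\pi(\sigma)\;\propto\;\exp\Bigl\{\beta\sum_{e\in E}\ind_e\Bigr\}.
\]
To construct the \emph{joint model}, take $\sigma\sim\pi$ and, independently,
i.i.d.\ Bernoulli$(p)$ variables $(\zeta_e)_{e\in E}$. Set
$\omega_e=\zeta_e\ind_e$, and let $A=\{e:\omega_e=1\}$ be the set of \emph{open}
edges. The law of $A$ is the random-cluster measure with $q=2$. The weight of
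$(\sigma,\omega)$ is proportional to
$\prod_e\bigl[(1-p)(1-\omega_e)+p\,\omega_e\ind_e\bigr]$. This has the following
consequence.

\begin{itemize}
\item[(J)] Given the states of some of the edges, $\sigma$ follows the Ising model
on the multigraph in which the given open edges are contracted and the given
closed edges are deleted. In particular, given $A$, the components of $(V,A)$
carry independent uniform signs, and the probability that $v$ and $w$ are
connected in $A$ equals $\E[\sigma_v\sigma_w]$.
\end{itemize}

We use the \emph{Griffiths inequalities} (see e.g.\ \cite{FV}): on any multigraph,
products of spins have nonnegative expectations and nonnegative covariances.
Hence their expectations increase with $\beta$ and with the edge set.

On $\Z^d$, $d\ge3$, let $\abs{x}$ be the maximum norm and
$\Lambda_R=\{x:\abs{x}\le R\}$. We write $\E_\beta$ for the limit of the Ising
models on $\Lambda_R$ with free boundary conditions. It is invariant under all
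lattice symmetries. Define
\[
S_\beta(x)=\E_\beta[\sigma_0\sigma_x],\qquad
\chi(\beta)=\sum_x S_\beta(x),\qquad
\frac1{\xi(\beta)}=-\lim_{n\to\infty}\frac1n\log S_\beta(ne_1),
\]
and let $U_4$ be the fourth joint cumulant of four spins. We need the following
classical facts, where $\beta_c\in(0,\infty)$ is the critical point.

\begin{itemize}
\item[(F1)] $\chi(\beta)<\infty$ for $\beta<\beta_c$, and $\chi(\beta)\to\infty$
as $\beta\uparrow\beta_c$ \cite{ABF,Sim}.

\item[(F2)] $S_\beta(x)\le e^{-\abs{x}/\xi(\beta)}$. Indeed, the Griffiths
inequalities show that $n\mapsto S_\beta(ne_1)$ is supermultiplicative and that
$S_\beta(x)^2\le S_\beta(2\abs{x}e_1)$.

\item[(F3)] For $0\le\beta_1<\beta_2<\beta_c$,
\[
S_{\beta_2}(x)-S_{\beta_1}(x)=\int_{\beta_1}^{\beta_2}\sum_e
\Cov_b(\sigma_0\sigma_x,\ind_e)\,db .
\]
This is clear in finite volume. It passes to the limit by dominated convergence,
because the Lebowitz inequality $U_4\le0$ \cite{Leb} bounds the term of
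$e=\{v,w\}$ by $S_{\beta_2}(v)S_{\beta_2}(x-w)+S_{\beta_2}(w)S_{\beta_2}(x-v)$.

\item[(F4)] Simon's inequality \cite{Sim}: for integers $\ell\ge1$ and
$\abs{x}\ge\ell$, we have $S_\beta(x)\le\sum_{\abs{y}=\ell}S_\beta(y)S_\beta(x-y)$.

\item[(F5)] The infrared bound \cite{FSS}: for $\beta<\beta_c$ and $R\ge1$,
\[
\sum_{x,y\in\Lambda_R}S_\beta(x-y)\;\le\; C_d\,\beta^{-1}R^{d+2}.
\]
\end{itemize}

\section{The algorithms} \label{sec:alg}

We regard a Markov chain that is reversible with respect to $\pi$ as a
self-adjoint operator on $L_2(\pi)$, with inner product
$\langle\cdot,\cdot\rangle$. Both chains below are irreducible and positive
semidefinite. Their \emph{spectral gap} is therefore
\[
\lambda(P)=\min_{f\text{ nonconstant}}\frac{\langle f,(I-P)f\rangle}{\Var(f)}.
\]

Let $P_vf$ be the conditional expectation of $f$ given all spins except
$\sigma_v$. The \emph{heat-bath dynamics} is
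$P_{\rm HB}=\frac1{\abs{V}}\sum_vP_v$. Its \emph{relaxation time} in sweeps is
$(\abs{V}\lambda(P_{\rm HB}))^{-1}$.

The \emph{Swendsen-Wang dynamics} samples $A$ given $\sigma$, and then a new
$\sigma$ given $A$. Thus $P_{\rm SW}f=\E\bigl[\E[f\mid A]\bigm|\sigma\bigr]$ and
\begin{equation}\label{eq:dirichlet}
\langle f,(I-P_{\rm SW})f\rangle=\E\bigl[(f-\E[f\mid A])^2\bigr].
\end{equation}
The \emph{integrated autocovariance} of an observable $F$ is
\[
\mathcal{C}_{\rm SW}(F)=\sum_{j\ge0}\Cov\bigl(F,P_{\rm SW}^{\,j}F\bigr).
\]
The average of $F$ over $m$ steps of the stationary chain has variance at most
$2\,\mathcal{C}_{\rm SW}(F)/m$.

\section{An exploration of the joint model} \label{sec:joint}

Fix a finite graph, a root $o\in V$ and an ordering of $E$. Put
$s_v=\sigma_o\sigma_v$. We consider observables of the form
\begin{equation}\label{eq:F}
F=\sum_{v\in V}c(v)\,s_v\qquad\text{with } c(v)\ge0\text{ for all }v,
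\end{equation}
and we write
\[
\kappa(F)=-\,\E\bigl[(F-\E F)^3\bigr].
\]

We explore the cluster of $o$, starting from $K_0=\{o\}$. In step $k\ge1$, let
$e_k$ be the first unexamined edge with exactly one endpoint in $K_{k-1}$, and
let $v_k$ be its other endpoint. We examine $\omega_{e_k}$. If it is $1$ we set
$K_k=K_{k-1}\cup\{v_k\}$, and otherwise $K_k=K_{k-1}$. We stop when there is no
such edge. If $N\le\abs{E}$ is the number of steps, then $K_N$ is the component
of $o$ in $(V,A)$.

Let $\F_k$ be generated by the results of the first $\min(k,N)$ steps. The event
$\{k\le N\}$ is $\F_{k-1}$-measurable, and on this event so are $e_k$ and $v_k$.
Given $\sigma$ and $\F_{k-1}$, the variables $\zeta_e$ of the unexamined edges
are still i.i.d.\ Bernoulli$(p)$. On $\{k\le N\}$ define
\[
X_k=\frac{1+s_{v_k}}2,\qquad r_k=\E[X_k\mid\F_{k-1}]>0,\qquad
\eta_k=X_k(\zeta_{e_k}-p)=\omega_{e_k}-pX_k .
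\]
The last equality holds because all spins in $K_{k-1}$ equal $\sigma_o$. Given
$\sigma$ and $\F_{k-1}$, the first three moments of $\eta_k$ are
\begin{equation}\label{eq:eta}
0,\qquad p(1-p)X_k,\qquad p(1-p)(1-2p)X_k .
\end{equation}

Now we define the corrected observables. Let $\Psi_0=F-\E F$ and
\[
u_k=\frac{\E[\Psi_{k-1}X_k\mid\F_{k-1}]}{(1-p)\,r_k},\qquad
\Psi_k=\Psi_{k-1}-u_k\eta_k .
\]
For $k>N$ we set $X_k=r_k=\eta_k=u_k=0$, and any event that refers to $e_k$ is
understood to include $k\le N$. Finally, put $\Psi=\Psi_{\abs{E}}$.

\begin{lemma}\label{lemma:prop}
For all $k$ the following holds.
\begin{enumerate}
\item[(i)] $\Psi_k=a_k+\sum_vc_k(v)s_v$ with $\F_k$-measurable coefficients and
$c_k\ge0$. Moreover, $\E[\Psi_k\mid\F_k]=0$ and $u_{k+1}\ge0$.
\item[(ii)] $\E[\Psi\mid A]=0$ and $\E[\Psi^3]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) by induction. The first two assertions are clear for $k=0$.
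Whenever they hold for $k$, we have on $\{k<N\}$
\[
\E[\Psi_kX_{k+1}\mid\F_k]
=\frac12\sum_vc_k(v)\Cov(s_v,s_{v_{k+1}}\mid\F_k)\;\ge\;0,
\]
by (J) and the Griffiths inequalities. So $u_{k+1}\ge0$.

Suppose now that (i) holds for $k-1$, and work on $\{k\le N\}$. Then
$\Psi_k=\Psi_{k-1}+pu_kX_k-u_k\omega_{e_k}$ has the stated form. By
\eqref{eq:eta} we have $\E[\Psi_k\mid\F_{k-1}]=0$. By the choice of $u_k$,
\[
\E[\Psi_k\,\omega_{e_k}\mid\F_{k-1}]
=p\,\E[\Psi_{k-1}X_k\mid\F_{k-1}]-p(1-p)r_ku_k=0 .
\]
Since $\F_k$ refines $\F_{k-1}$ only by the value of $\omega_{e_k}\in\{0,1\}$,
these two equations give $\E[\Psi_k\mid\F_k]=0$.

For (ii), note that $s_v=1$ for $v\in K_N$, and that $\E[s_v\mid A]=0$ for
$v\notin K_N$ by (J). Together with (i) this shows that
$\Psi=\sum_{v\notin K_N}c_{\abs{E}}(v)s_v$, where the coefficients are
determined by $A$. Reversing all spins outside $K_N$ preserves the conditional
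law of $\sigma$ given $A$ and changes the sign of $\Psi$. Hence $\Psi$ is
symmetric given $A$.
\end{proof}

The first three powers of the coefficients $u_k$ obey exact sum rules.

\begin{lemma}\label{lemma:sums}
For every $F$ as in \eqref{eq:F} and every $e\in E$,
\begin{align}
(1-p)\sum_k\E[r_ku_k\,;\,e_k=e]&=\Cov(F,\ind_e),\label{eq:one}\\
p(1-p)\sum_k\E[r_ku_k^2]&=\E[\Psi^2]-\Var(F),\label{eq:two}\\
p(1-p)(2-p)\sum_k\E[r_ku_k^3]&=\kappa(F).\label{eq:three}
\end{align}
\end{lemma}

\begin{proof}
We have $F-\E F=\Psi+\sum_ku_k\eta_k$, and $\E[\Psi\,\omega_e]=0$ by
Lemma~\ref{lemma:prop}(ii). Thus
\[
p\Cov(F,\ind_e)=\Cov(F,\omega_e)=\sum_k\E[u_k\eta_k\,\omega_e].
\]
Condition the $k$-th term on $\sigma$ and $\F_{k-1}$. If $e_k\ne e$, then
$\omega_e$ is either determined or independent of $\eta_k$, so the contribution
is zero. If $e_k=e$, the contribution is $p(1-p)u_kX_k$. This proves
\eqref{eq:one}.

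The variables $\Psi_{k-1}$ and $u_k$ are determined by $\sigma$ and $\F_{k-1}$.
So \eqref{eq:eta} gives
$\E[\Psi_k^2]-\E[\Psi_{k-1}^2]=p(1-p)\E[r_ku_k^2]$, and summing over $k$ yields
\eqref{eq:two}. In the same way,
\[
\begin{split}
\E[\Psi_k^3]-\E[\Psi_{k-1}^3]
&=3p(1-p)\,\E[u_k^2\,\Psi_{k-1}X_k]-p(1-p)(1-2p)\,\E[u_k^3X_k]\\
&=p(1-p)\bigl(3(1-p)-(1-2p)\bigr)\,\E[r_ku_k^3]\\
&=p(1-p)(2-p)\,\E[r_ku_k^3],
\end{split}
\]
where the second line uses $\E[\Psi_{k-1}X_k\mid\F_{k-1}]=(1-p)r_ku_k$. Summing
over $k$ and using $\E[\Psi^3]=0$ proves \eqref{eq:three}.
\end{proof}

\section{Main inequality} \label{sec:main}

For a set $B$ of edges let
\[
\rho(B)=\sum_{\{v,w\}\in B}\bigl(\E[\sigma_o\sigma_v]+\E[\sigma_o\sigma_w]\bigr).
\]

\begin{theorem}\label{th:main}
Let $G$ be a finite graph, $\beta>0$, and let $F$ be as in \eqref{eq:F}. Then for
every $B\subset E$
\begin{equation}\label{eq:main}
\Bigl(\sum_{e\in B}\Cov(F,\ind_e)\Bigr)^{3}
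\;\le\;\frac{\kappa(F)\,\rho(B)^2}{e^{2\beta}-1}.
\end{equation}
The same holds on $\Z^d$ for $\beta<\beta_c$, for finitely supported $c$ and any
set $B$ of edges.
\end{theorem}

We first record two corollaries. The first one is a differential inequality for
the susceptibility on $\Z^d$. Put
\[
D(\beta)=\sum_x\sum_e\Cov_\beta(\sigma_0\sigma_x,\ind_e),\qquad
\chi_4(\beta)=\sum_{x,y,z}\abs{U_4(0,x,y,z)} .
\]
By (F3), $\chi$ is locally absolutely continuous on $(0,\beta_c)$ with
derivative $D$.

\begin{corollary}\label{coro:chi}
On $\Z^d$ we have, for $0<\beta<\beta_c$,
\[
D(\beta)^3\;\le\;\frac{4d^2}{e^{2\beta}-1}\,\chi(\beta)^2\,\chi_4(\beta).
\]
\end{corollary}

\begin{proof}
Take $o=0$ and $F=\sum_{x\in\Lambda_R}\sigma_0\sigma_x$. Then
\[
\kappa(F)\le3\,\E[F]\,\E[F^2]-\E[F^3]
=-\sum_{x,y,z\in\Lambda_R}U_4(0,x,y,z)\le\chi_4 .
\]
If $B$ is the set of all edges, then $\rho(B)=2d\chi$. Apply
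Theorem~\ref{th:main} and let $R\to\infty$.
\end{proof}

The second one, which follows from Lemma~\ref{lemma:sums} directly, concerns
the Swendsen-Wang dynamics. Li and Sokal \cite{LS} bounded its autocorrelation
time from below by the specific heat. Here is a bound from above by static
quantities.

\begin{corollary}\label{coro:SW}
On every finite graph and for every $F$ as in \eqref{eq:F},
\[
\mathcal{C}_{\rm SW}(F)\;\le\;\Var(F)+\sqrt{\kappa(F)\,\Cov(F,\abs{A})}.
\]
In particular,
$\mathcal{C}_{\rm SW}(\sigma_x\sigma_y)\le1+\Var(\abs{A})^{1/4}$ for all
$x,y\in V$.
\end{corollary}

\begin{proof}
Let $f=\sum_{j\ge0}P_{\rm SW}^{\,j}\Psi_0$, so that
\[
\mathcal{C}_{\rm SW}(F)=\E[f\Psi_0]=\langle f,(I-P_{\rm SW})f\rangle .
\]
Since $\E[u_k\eta_k\mid\sigma]=0$ and $\E[\Psi\mid A]=0$, we have
\[
\E[f\Psi_0]=\E[f\Psi]=\E\bigl[(f-\E[f\mid A])\,\Psi\bigr].
\]
By \eqref{eq:dirichlet} and the Cauchy-Schwarz inequality this gives
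$\mathcal{C}_{\rm SW}(F)\le\E[\Psi^2]$.

Summing \eqref{eq:one} over $e$ gives
$p(1-p)\sum_k\E[r_ku_k]=\Cov(F,\abs{A})$. Since $u_k\ge0$, the Cauchy-Schwarz
inequality and \eqref{eq:three} bound the left side of \eqref{eq:two} by
$\sqrt{\kappa(F)\Cov(F,\abs{A})}$. This proves the first claim.

For $F=\sigma_x\sigma_y$ take $o=x$ and let $a=\E F$. Then $\Var(F)\le1$ and
$\kappa(F)=2a(1-a^2)\le1$, which gives the second claim.
\end{proof}

Note that $\Var(\abs{A})\le\Var(\sum_e\ind_e)+\abs{E}$. On graphs of bounded
degree and bounded specific heat the last bound is therefore
$\mathcal{O}(\abs{V}^{1/4})$.

\subsection{Proof of Theorem \ref{th:main}}

An edge is examined at most once, and only if one of its endpoints belongs to
$K_N$. Hence (J) gives
\[
\sum_k\E[r_k\,;\,e_k\in B]\;\le\;
\sum_{e\in B}\mathbb{P}(e\text{ is examined})\;\le\;\rho(B).
\]
Recall that $u_k\ge0$. By \eqref{eq:one}, H\"older's inequality and
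\eqref{eq:three},
\[
\begin{split}
\Bigl(\sum_{e\in B}\Cov(F,\ind_e)\Bigr)^3
&=(1-p)^3\Bigl(\sum_k\E[r_ku_k\,;\,e_k\in B]\Bigr)^3\\
&\le(1-p)^3\,\rho(B)^2\sum_k\E[r_ku_k^3]
\;=\;\frac{(1-p)^2}{p(2-p)}\,\rho(B)^2\,\kappa(F).
\end{split}
\]
Since $p(2-p)/(1-p)^2=e^{2\beta}-1$, this is \eqref{eq:main}.

On $\Z^d$, for finite $B$, both sides of \eqref{eq:main} involve only finitely
many spins, so the inequality passes to the limit. Infinite sets $B$ follow by
monotone convergence, because all covariances on the left are nonnegative.
\qed

\section{Bounds on the lattice and on the torus} \label{sec:lattice}

We now turn to the results announced in the introduction. Throughout,
$t=\beta_c-\beta$.

\begin{theorem}\label{th:three}
There are constants $C,t_0>0$ such that the Ising model on $\Z^3$ satisfies
\[
\xi(\beta)\;\ge\;t^{-3/5}\exp\Bigl\{-C\sqrt{\log(1/t)}\Bigr\}
\qquad\text{for all }0<t<t_0 .
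\]
In particular,
\[
\liminf_{\beta\uparrow\beta_c}\,
\frac{\log\xi(\beta)}{\log\bigl(1/(\beta_c-\beta)\bigr)}\;\ge\;\frac35 .
\]
\end{theorem}

\begin{theorem}\label{th:four}
The Ising model on $\Z^4$ satisfies
$(\beta_c-\beta)\,\chi(\beta)\to\infty$ as $\beta\uparrow\beta_c$.
\end{theorem}

Let $T_{L,d}=(\Z/L\Z)^d$, and let $\gamma_L(\beta)=L^d\lambda(P_{\rm HB})$ be the
inverse relaxation time of the heat-bath dynamics on $T_{L,d}$. Put
$\gamma(\beta)=\limsup\gamma_L(\beta)$, where $L\to\infty$ through even integers.

\begin{corollary}\label{coro:HB}
For $d=3$ there are constants $C,t_0>0$ such that
\[
\gamma(\beta)\;\le\;t^{6/5}\exp\Bigl\{C\sqrt{\log(1/t)}\Bigr\}
\qquad\text{for all }0<t<t_0 .
\]
For $d=4$ we have $\gamma(\beta)=o(t)$ as $t\downarrow0$.
\end{corollary}

The idea for Theorem~\ref{th:three} is as follows. At scale $\ell$, inequality
\eqref{eq:main} and the infrared bound limit the logarithmic derivative of the
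correlations to about $\ell^{5/3}$. So the correlations at that scale survive
when $\beta$ is lowered by about $\ell^{-5/3}$.

\begin{proof}[Proof of Theorem \ref{th:three}]
We write $C$ for absolute constants that may change from line to line. Let $\ell$
be a large integer, and put
\[
k=\bigl\lceil\sqrt{\log\ell}\,\bigr\rceil,\qquad R=\ell\,(\log\ell)^2,\qquad
\Theta_n(b)=\sum_{\abs{x}\ge n}S_b(x)\quad(n\ge0\text{ real}).
\]

\emph{Step 1: a temperature that matches the scale $\ell$.}
Let $\phi(b)=\sum_{\abs{y}=\ell}S_b(y)$. By (F3) this function is continuous on
$[0,\beta_c)$, and $\phi(0)=0$. If $\phi(b)\le1/2$, then iterating (F4) gives
\begin{equation}\label{eq:decay}
S_b(x)\le2^{-\lfloor\abs{x}/\ell\rfloor}\qquad\text{for all }x,
\end{equation}
and hence $\chi(b)\le C\ell^3$. By (F1) this cannot hold for all $b<\beta_c$.
So there is $b_*\in(0,\beta_c)$ with $\phi(b_*)=1/2$. From \eqref{eq:decay} we
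get, for large $\ell$,
\begin{equation}\label{eq:tails}
\Theta_\ell(b_*)\ge\frac12,\qquad \Theta_0(b_*)\le C\ell^3,\qquad
\sum_{\abs{x}>R}S_{b_*}(x)\le\frac12 .
\end{equation}

\emph{Step 2: a regular scale.}
By \eqref{eq:tails}, the product of the $k$ ratios
$\Theta_{n/4}(b_*)/\Theta_n(b_*)$ with $n=\ell4^{-j}$, $0\le j<k$, is at most
$2C\ell^3$. For large $\ell$ this is at most $e^{4k^2}$. Hence there is
$n\in[\ell4^{-k},\ell]$ with
\begin{equation}\label{eq:regular}
\Theta_{n/4}(b_*)\le e^{4k}\,\Theta_n(b_*).
\end{equation}
For large $\ell$ we have $n\ge2$. Take $o=0$ and define
\[
F=\sum_{n\le\abs{x}\le R}\sigma_0\sigma_x,\qquad f(b)=\E_b[F],\qquad f_*=f(b_*).
\]
The sum contains the shell $\abs{x}=\ell$, so $f_*\ge1/2$. By \eqref{eq:tails}
we then have $\Theta_n(b_*)\le f_*+\frac12\le2f_*$.

\emph{Step 3: the derivative of $f$.}
Let $B$ be the set of edges both of whose endpoints have norm at least $n/4$,
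and let $\abs{x}\ge n$. The map $y\mapsto x-y$ preserves $\E_b$ and exchanges $0$
and $x$. Every edge lies in $B$ or in the image of $B$ under this map, since
otherwise $\abs{x}<n/2+1\le n$. All the covariances
$\Cov_b(\sigma_0\sigma_x,\ind_e)$ are nonnegative, so
\[
\sum_e\Cov_b(\sigma_0\sigma_x,\ind_e)\le2\sum_{e\in B}\Cov_b(\sigma_0\sigma_x,\ind_e).
\]
The same inequality then holds with $F$ in place of $\sigma_0\sigma_x$.

Now let $\beta_c/2\le b\le b_*$. By monotonicity in $b$ and \eqref{eq:regular},
\[
\rho(B)\le6\,\Theta_{n/4}(b_*)\le12\,e^{4k}f_* .
\]
The Griffiths inequalities give $\E_b[F]\ge0$ and $\E_b[F^3]\ge0$. Together with
(F5) this yields
\[
\kappa(F)=3\,\E_b[F]\,\E_b[F^2]-\E_b[F^3]-2\,\E_b[F]^3
\le3f_*\sum_{x,y\in\Lambda_R}S_b(x-y)\le Cf_*R^5 .
\]
Theorem~\ref{th:main} therefore gives
\begin{equation}\label{eq:derivative}
\sum_e\Cov_b(F,\ind_e)\;\le\;C\,(f_*R^5)^{1/3}\,(e^{4k}f_*)^{2/3}
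\;\le\;\frac{f_*}{2\delta_\ell},
\end{equation}
where $\delta_\ell=\ell^{-5/3}\exp\{-C_1\sqrt{\log\ell}\}$ and $C_1$ is a
sufficiently large absolute constant.

\emph{Step 4: conclusion.}
Let $\beta\in[\beta_c/2,\beta_c)$ satisfy $\beta_c-\beta\le\delta_\ell$. If
$\beta\ge b_*$, then $f(\beta)\ge f_*$. If $\beta<b_*$, then
$b_*-\beta\le\delta_\ell$, so (F3) and \eqref{eq:derivative} give
$f(\beta)\ge f_*/2$. In both cases (F2) yields
\[
\frac14\le f(\beta)\le(2R+1)^3\,e^{-n/\xi(\beta)} .
\]
Consequently,
\[
\xi(\beta)\;\ge\;\frac{\ell\,4^{-k}}{\log\bigl(4(2R+1)^3\bigr)}
\;\ge\;\ell\,\exp\bigl\{-C\sqrt{\log\ell}\,\bigr\}.
\]
Given a small $t$, choose
$\ell=\bigl\lfloor t^{-3/5}\exp\{-C_1\sqrt{\log(1/t)}\}\bigr\rfloor$. Then $\ell$
is large and $\log\ell\le\log(1/t)$, so that $\delta_\ell\ge t$. The last
display now proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:four}]
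Let $B_\ell(\beta)=\sum_{x\in\Lambda_\ell}S_\beta(x)^2$ and
\[
\mathcal{T}(x_1,\dots,x_4)=\sum_{y}\prod_{i=1}^4S_\beta(x_i-y).
\]
We use three known results for $d=4$.
\begin{enumerate}
\item $\abs{U_4}\le2\,\mathcal{T}$ for all points \cite{A}.
\item There are $c,C>0$ such that
$\abs{U_4}\le C\,B_\ell(\beta)^{-c}\,\mathcal{T}$ whenever $\beta\le\beta_c$,
$\ell\le\xi(\beta)$ and the four points are at mutual distance larger than $\ell$
\cite[Theorem~1.3]{ADC}.
\item $B_\ell(\beta_c)\to\infty$ as $\ell\to\infty$ \cite{DCP}.
\end{enumerate}
Fix $\ell$. By (F1) and (F2) we have $\xi(\beta)\ge\ell$ for $\beta$ close to
$\beta_c$. The sum of $\mathcal{T}(0,x,y,z)$ over all $x,y,z$ is $\chi^4$. The
part of this sum in which a prescribed pair of the four points is within distance
$\ell$ is at most $(2\ell+1)^4\chi^3$. There are six pairs, so
\[
\frac{\chi_4(\beta)}{\chi(\beta)^4}\;\le\;
\frac{C}{B_\ell(\beta)^{c}}+\frac{12(2\ell+1)^4}{\chi(\beta)} .
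\]
Each $S_\beta(x)$ is a supremum of continuous increasing functions of $\beta$,
and hence left-continuous. Letting first $\beta\uparrow\beta_c$ and then
$\ell\to\infty$, we obtain $\chi_4/\chi^4\to0$. By Corollary~\ref{coro:chi} this
implies $D/\chi^2\to0$. Using (F1) once more,
\[
\frac1{\chi(\beta)}=\int_\beta^{\beta_c}\frac{D(b)}{\chi(b)^2}\,db
=o(\beta_c-\beta).\qedhere
\]
\end{proof}

For Corollary~\ref{coro:HB} we need one more lemma. Its second bound is a case of
the theorem of Gosset and Huang \cite{GH}, whose proof relies on the
detectability lemma in the form given in \cite{AAV}. We include the short
argument for our setting.

\begin{lemma}\label{lemma:gap}
For $0<\beta<\beta_c$ we have $\gamma(\beta)\le\chi(\beta)^{-1}$ and
$\gamma(\beta)\le16d^2\,\xi(\beta)^{-2}$.
\end{lemma}

\begin{proof}
Consider $T_{L,d}$ with $L$ even. Then $\gamma_L$ is the smallest eigenvalue of
$H=\sum_v(I-P_v)$ on functions of mean zero. By the Griffiths inequalities, the
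limit inferior of $\E[\sigma_0\sigma_x]$ as $L\to\infty$ is at least
$S_\beta(x)$. The test function $M=\sum_v\sigma_v$ has
$\langle M,HM\rangle\le L^d$ and $\Var(M)=L^d\sum_x\E[\sigma_0\sigma_x]$. This
gives the first bound, and in particular $\gamma\le1$.

The orthogonal projections $P_v$ and $P_w$ commute unless $v$ and $w$ are
adjacent. Let $\Pi_0$ and $\Pi_1$ be their products over the even and the odd
vertices, respectively. Take $f_0$ of mean zero with $\Pi_1f_0=f_0$. List the
even vertices as $w_1,w_2,\dots$, and put $f_i=P_{w_i}f_{i-1}$ and $g=\Pi_0f_0$.
For odd $v$, the quantity $\norm{(I-P_v)f_i}$ vanishes for $i=0$. In step $i$ it
does not increase unless $w_i$ is adjacent to $v$, and then it increases by at
most $\norm{f_i-f_{i-1}}$. Hence
\[
\begin{split}
\gamma_L\norm{g}^2\le\langle g,Hg\rangle
&=\sum_{v\text{ odd}}\norm{(I-P_v)g}^2\\
&\le4d^2\sum_i\norm{f_i-f_{i-1}}^2=4d^2\bigl(\norm{f_0}^2-\norm{g}^2\bigr).
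\end{split}
\]
So on functions of mean zero, the operator $W=\Pi_1\Pi_0\Pi_1$ has its spectrum
in $[0,(1+a)^{-1}]$, where $a=\gamma_L/(4d^2)$.

Let $x=(2j+1)e_1$ and $L>4j+2$. If $h$ depends only on the spins in a set not
containing $0$, then $\Pi_0$ and $\Pi_1$ act on $h$ only through the factors
$P_w$ with $w$ in that set. Thus they leave $\langle\sigma_0,h\rangle$ unchanged,
and they enlarge the set by at most its neighbors. Since
$W^i=\Pi_1(\Pi_0\Pi_1)^i$ for $i\ge1$, it follows that
$\langle\sigma_0,W^i\sigma_x\rangle=\E[\sigma_0\sigma_x]$ for $0\le i\le j$.

Let $T_j$ be the Chebyshev polynomial of degree $j$, and let
$Q(s)=T_j(2(1+a)s-1)/T_j(1+2a)$. Then $Q(1)=1$, so
\[
\E[\sigma_0\sigma_x]=\langle\sigma_0,Q(W)\sigma_x\rangle
\le\frac1{T_j(1+2a)}\le2\,(1+2\sqrt a\,)^{-j}.
\]
Letting $L\to\infty$ along a sequence with $\gamma_L\to\gamma$, we get
$S_\beta((2j+1)e_1)\le2(1+\sqrt\gamma/d)^{-j}$ for all $j$. Therefore
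$2/\xi\ge\log(1+\sqrt\gamma/d)\ge\sqrt\gamma/(2d)$, which is the second bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:HB}]
For $d=3$, combine the second bound of Lemma~\ref{lemma:gap} with
Theorem~\ref{th:three}. For $d=4$, combine the first bound with
Theorem~\ref{th:four}.
\end{proof}

\begin{remark}
If one assumes power laws $D/\chi\approx t^{-1}$ and
$\chi_4/\chi\approx t^{-2\Delta}$, then Corollary~\ref{coro:chi} says that the gap
exponent satisfies $\Delta\ge3/2$. Equality holds in mean-field theory, so the
powers in Corollary~\ref{coro:chi} should be optimal for general $d$. In any
dimension $d\ge3$ the proof of Theorem~\ref{th:three} gives the exponent
$3/(d+2)$, which is Flory's formula from polymer physics. It does not reach the
predicted value $0.630$ for $d=3$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A} M.~Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models.
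Parts I and II, \emph{Comm. Math. Phys.} 86 (1982), 1--48.

\bibitem{ABF} M.~Aizenman, D.~J.~Barsky and R.~Fern\'andez, The phase transition in
a general class of Ising-type models is sharp, \emph{J. Stat. Phys.} 47 (1987),
343--374.

\bibitem{ADC} M.~Aizenman and H.~Duminil-Copin, Marginal triviality of the scaling
limits of critical 4D Ising and $\varphi_4^4$ models, \emph{Ann. of Math.} 194
(2021), 163--235.

\bibitem{AF} M.~Aizenman and R.~Fern\'andez, On the critical behavior of the
magnetization in high-dimensional Ising models, \emph{J. Stat. Phys.} 44 (1986),
393--454.

\bibitem{AAV} A.~Anshu, I.~Arad and T.~Vidick, Simple proof of the detectability
lemma and spectral gap amplification, \emph{Phys. Rev. B} 93 (2016), 205142.

\bibitem{BBS} R.~Bauerschmidt, D.~C.~Brydges and G.~Slade, Scaling limits and
critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model,
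\emph{J. Stat. Phys.} 157 (2014), 692--742.

\bibitem{CJMYZ} X.~Chen, Z.~Ju, T.~Miao, Y.~Yin and X.~Zhang, Edge-tilting field
dynamics: rapid mixing at the uniqueness threshold and optimal mixing for
Swendsen-Wang dynamics, arXiv:2604.10525.

\bibitem{DM} V.~Dewan and S.~Muirhead, Upper bounds on the one-arm exponent for
dependent percolation models, \emph{Probab. Theory Related Fields} 185 (2023),
41--88.

\bibitem{DLP} J.~Ding, E.~Lubetzky and Y.~Peres, The mixing time evolution of Glauber
dynamics for the mean-field Ising model, \emph{Comm. Math. Phys.} 289 (2009),
725--764.

\bibitem{DCP} H.~Duminil-Copin and R.~Panis, New lower bounds for the (near) critical
Ising and $\varphi^4$ models' two-point functions, \emph{Comm. Math. Phys.} 406
(2025).

\bibitem{ES} R.~G.~Edwards and A.~D.~Sokal, Generalization of the
Fortuin-Kasteleyn-Swendsen-Wang representation and Monte Carlo algorithm,
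\emph{Phys. Rev. D} 38 (1988), 2009--2012.

\bibitem{FGZ} W.~Feng, H.~Guo and Y.~Zhang, An $\widetilde O(n^2)$-time sampler for
zero-field ferromagnetic Ising models, arXiv:2609.26197.

\bibitem{FV} S.~Friedli and Y.~Velenik, \emph{Statistical Mechanics of Lattice
Systems}, Cambridge University Press, 2017.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer, Infrared bounds, phase
transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976),
79--95.

\bibitem{GH} D.~Gosset and Y.~Huang, Correlation length versus gap in
frustration-free systems, \emph{Phys. Rev. Lett.} 116 (2016), 097202.

\bibitem{GHS} R.~B.~Griffiths, C.~A.~Hurst and S.~Sherman, Concavity of magnetization
of an Ising ferromagnet in a positive external field, \emph{J. Math. Phys.} 11
(1970), 790--795.

\bibitem{GJ} H.~Guo and M.~Jerrum, Random cluster dynamics for the Ising model is
rapidly mixing, \emph{Ann. Appl. Probab.} 28 (2018), 1292--1313.

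\bibitem{HT} T.~Hara and H.~Tasaki, A rigorous control of logarithmic corrections in
four-dimensional $\varphi^4$ spin systems. II, \emph{J. Stat. Phys.} 47 (1987),
99--121.

\bibitem{KPSV} F.~Kos, D.~Poland, D.~Simmons-Duffin and A.~Vichi, Precision islands in
the Ising and $O(N)$ models, \emph{J. High Energy Phys.} 08 (2016), 036.

\bibitem{Leb} J.~L.~Lebowitz, GHS and other inequalities, \emph{Comm. Math. Phys.} 35
(1974), 87--92.

\bibitem{LS} X.-J.~Li and A.~D.~Sokal, Rigorous lower bound on the dynamic critical
exponents of the Swendsen-Wang algorithm, \emph{Phys. Rev. Lett.} 63 (1989),
827--830.

\bibitem{LNNP} Y.~Long, A.~Nachmias, W.~Ning and Y.~Peres, A power law of order $1/4$
for critical mean field Swendsen-Wang dynamics, \emph{Mem. Amer. Math. Soc.} 232
(2014).

\bibitem{OS} R.~O'Donnell and R.~A.~Servedio, Learning monotone decision trees in
polynomial time, \emph{SIAM J. Comput.} 37 (2007), 827--844.

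\bibitem{Sim} B.~Simon, Correlation inequalities and the decay of correlations in
ferromagnets, \emph{Comm. Math. Phys.} 77 (1980), 111--126.

\bibitem{U} M.~Ullrich, Swendsen-Wang is faster than single-bond dynamics,
arXiv:1201.5793.

\end{thebibliography}

\end{document}
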